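# Abnormal minimizers are exactly the obstruction to semiconcavity of analytic sub-Riemannian distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a complete real-analytic sub-Riemannian manifold, in particular on any Carnot group, we prove that the squared distance from $x$ is semiconcave near $y$ if and only if no abnormal minimizer joins $x$ to $y$. The failure of semiconcavity is always of first order, so it persists for every modulus. The equivalence is false for $C^\infty$ structures. This settles a question of Barilari and Rizzi, and extends results of Montanari–Morbidelli and Li–Zhang on special step-two groups.

## 1. Introduction

Let $M$ be a connected $n$-manifold and let $X_1,\dots,X_m$ be smooth bracket-generating vector fields, not necessarily independent. We assume that the sub-Riemannian distance $d$ is complete. The structure is *analytic* if $M$ and the $X_i$ are real-analytic. Fix $x\in M$ and put
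$$f=\tfrac12 d(x,\cdot)^2 .$$
Let $\operatorname{Abn}(x)$ be the set of endpoints of abnormal minimizers starting at $x$.

We say that $f$ is *semiconcave near* $y$ if, in a coordinate ball around $y$,
$$f(z+h)+f(z-h)-2f(z)\le C|h|^2 .$$
It is *semiconcave with modulus* $\omega$, where $\omega$ is nondecreasing and $\omega(0+)=0$, if
$$\theta f(z)+(1-\theta)f(z')-f(\theta z+(1-\theta)z')\le\theta(1-\theta)|z-z'|\,\omega(|z-z'|)\qquad(0\le\theta\le1).$$
Let $\operatorname{SC}(x)$ be the set of points near which $f$ is not semiconcave.

### Previous results

- Cannarsa–Rifford [CR] and Figalli–Rifford [FR] proved semiconcavity in the absence of abnormal minimizers, that is, $\operatorname{SC}(x)\subset\operatorname{Abn}(x)$.
- Montanari and Morbidelli [MM, Theorem 1.1] considered step-two Carnot groups. They proved that
$$d(0,y+\beta\tau)-d(0,y)\ge c|\beta|\qquad(|\beta|\le 1)\tag{1}$$
for some vertical vector $\tau$, when $y\in\operatorname{Abn}(0)$ lies in the first layer, and for all $y\in\operatorname{Abn}(0)$ when the group is free. They also treated the Engel group. They left open the case of a general abnormal point, even in step two.
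- Barilari and Rizzi [BR, §4.2, (29)] asked whether $\operatorname{SC}(x)=\operatorname{Abn}(x)$ in general. We use the neighbourhood definition of $\operatorname{SC}(x)$, which is the intended one; see the footnote in the introduction of [LZ].
- Li and Zhang [LZ] gave a positive answer for GM-groups, a proper subclass of step-two groups that includes those of corank two. They have related results for some further step-two groups.

To my knowledge, the question has remained open for general step-two groups, and hence for general Carnot groups.

### New results

In a chart around $z$, define the *first-order defect*
$$\kappa(z)=\lim_{r\downarrow0}\ \sup_{|z'-z|<r,\ 0<|h|<r}\frac{f(z'+h)+f(z'-h)-2f(z')}{|h|}.$$

**Theorem 1.** *Let the structure be analytic, let $\gamma:[0,1]\to M$ be an abnormal minimizer from $x$, and let $0<a<1$. Then either $f$ is not Lipschitz in any coordinate neighbourhood of $\gamma(a)$, or $\kappa(\gamma(a))>0$ in every chart.*

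No assumption is made on the step, on the corank of $\gamma$, or on conjugate points. In step two, $f$ is locally Lipschitz [AL], so the second alternative always holds.

**Theorem 2.** *Let the structure be analytic. For $y\in M$ the following are equivalent:*

1. *$y\notin\operatorname{Abn}(x)$;*
2. *$f$ is semiconcave near $y$;*
3. *$f$ is semiconcave near $y$ with some modulus;*
4. *in a coordinate neighbourhood of $y$, $f$ is Lipschitz and $\kappa\le0$.*

*In particular $\operatorname{SC}(x)=\operatorname{Abn}(x)$. Moreover, if $f$ is $C^1$ near $y$, then it is real-analytic near $y$.*

Away from $x$, both theorems hold equally for $d(x,\cdot)=\sqrt{2f}$.

Without analyticity the global equivalence survives, but the local one does not.

**Theorem 3.**

*(a) For every complete smooth structure, $f$ is locally semiconcave on $M\setminus\{x\}$ if and only if $\operatorname{Abn}(x)\subset\{x\}$.*

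*(b) There are a complete smooth rank-two structure on an open subset of $\mathbb R^4$, with coordinates $(s,r,z_1,z_2)$, and points $x\ne y$ such that $y\in\operatorname{Abn}(x)$ and*
$$d(x,\cdot)=4+z_1-|z_2|\quad\text{near }y .$$
*Thus $\operatorname{SC}(x)\neq\operatorname{Abn}(x)$.*

Part (a) is a short calibration argument, included for completeness. The main results are Theorems 1, 2 and 3(b).

**Remark.** The base point in Theorem 1 is allowed to move. The fixed-endpoint estimate (1) does not extend to all abnormal endpoints, even in step two.

To see this, consider the group $\mathbb C^3\times\mathbb R^2$ in which a horizontal loop with signed areas $\alpha_1,\alpha_2,\alpha_3$ in the three factors ends at $t=(\alpha_1+\alpha_2+\alpha_3,\ \alpha_2-\alpha_3)$. By the isoperimetric inequality,
$$d(0,(0,t))^2=4\pi\min\sum_j|\alpha_j|=4\pi t_1\qquad\text{for }|t_2|\le t_1 .$$
A circle in the first factor is an abnormal minimizer ending at $t=(1,0)$. The distance is smooth in $t$ there, so (1) fails for every vertical $\tau$.

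## 2. Preliminaries

For $u\in\mathcal H=L^2([0,1];\mathbb R^m)$, let $\gamma_u$ solve $\dot\gamma=\sum u_iX_i(\gamma)$ with $\gamma(0)=x$. Put $E(u)=\gamma_u(1)$ and $J(u)=\frac12\|u\|^2$. Then $f(y)=\min\{J(u):E(u)=y\}$. The *excess*
$$\operatorname{exc}(u)=J(u)-f(E(u))\ge0$$
vanishes exactly at minimizing controls. A control is *abnormal* if $dE(u)$ is not onto. "Lipschitz" refers to coordinates unless stated otherwise.

We use the following standard facts; see [ABB] and [BR, §2].

**(F1)** The map $E$ is smooth on $\mathcal H$. Its first two derivatives, measured with an auxiliary Riemannian metric, are bounded on bounded sets. The minimizing controls with endpoints in a given compact set form a compact subset of $\mathcal H$.

**(F2)** On $T^*M$ put $\ell_i(\lambda)=\langle\lambda,X_i\rangle$, $\ell=(\ell_1,\dots,\ell_m)$ and $H=\frac12|\ell|^2$. For $q\in T^*_{E(u)}M$,
$$(dE(u)^*q)(t)=\ell(\lambda(t)),\qquad\text{where}\quad\dot\lambda=\sum u_i\vec\ell_i(\lambda),\quad\lambda(1)=q.\tag{2}$$
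This equation is linear along the fibres. So $u$ is abnormal exactly when it has a nonzero solution over $\gamma_u$ with $\ell(\lambda)\equiv0$. In particular, subarcs of abnormal curves are abnormal.

The Hamiltonian field $\vec H=\sum\ell_i\vec\ell_i$ is complete. For $q\in T^*M$ define
$$N_q(t)=\ell\big(e^{(t-1)\vec H}q\big).$$
A control $u$ is *normal* if $u=dE(u)^*q$ for some $q$, and then $u=N_q$. For an analytic structure, $(q,t)\mapsto N_q(t)$ is analytic.

If $f$ is differentiable at $y$ and $u$ is a minimizer to $y$, then differentiating $\operatorname{exc}$ at its minimum $u$ gives (compare [RT])
$$u=dE(u)^*df(y)=N_{df(y)}.\tag{3}$$

**(F3)** Write $\exp_x=\pi\circ e^{\vec H}|_{T_x^*M}$. If $t\mapsto\exp_x(t\lambda)$ is minimizing on $[0,T]$ and has no abnormal subarc, then $t\lambda$ is a regular point of $\exp_x$ for $0<t<T$. If the minimizer to $y$ is unique and not abnormal, and its initial covector is a regular point of $\exp_x$, then $f$ is smooth near $y$. See [BR, Theorems 17 and 19].

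## 3. A quadratic lower bound for the excess

The first lemma is a quantitative form of the exact penalization argument of nonsmooth analysis. It does not require analyticity.

**Lemma 4.** *Suppose that $f$ is Lipschitz near $y$, and let $R>0$. There are a neighbourhood $U$ of $y$, a compact set $K\subset T^*M$ and a constant $C$ with the following property. If $\|v\|\le R$ and $E(v)\in U$, then some $q\in K\cap T^*_{E(v)}M$ satisfies*
$$\|v-dE(v)^*q\|^2+\|v-N_q\|^2\le C\operatorname{exc}(v).$$
*In particular, every minimizer to $y$ is normal.*

*Proof.* Let $f$ be $L$-Lipschitz on a small coordinate ball $B$ centred at $y$, and let $U$ be the concentric ball of half the radius. Write $D=dE(v)$. By (F1) there are $r,C_0>0$, independent of $v$, such that $\|w\|\le r$ implies
$$E(v+w)\in B,\qquad|E(v+w)-E(v)-Dw|\le C_0\|w\|^2 .$$
Since $f(E(v))\le J(v+w)+L|E(v+w)-E(v)|$, we obtain, with $C_1=LC_0+\frac12$,
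$$-\operatorname{exc}(v)\le\langle v,w\rangle+L|Dw|+C_1\|w\|^2.\tag{4}$$

Let $q$ minimize $\|v-D^*q\|$ over $|q|\le L$, and put $\rho=v-D^*q$. Then $\|\rho\|\le R$, and $\langle\rho,D^*q'\rangle\le\langle\rho,D^*q\rangle$ for all $|q'|\le L$. Hence $L|D\rho|=\langle\rho,D^*q\rangle$.

Take $w=-\tau\rho$ in (4), where $\tau=\min\{r/R,\,1/(2C_1)\}$. This gives
$$-\operatorname{exc}(v)\le-\tau\|\rho\|^2+C_1\tau^2\|\rho\|^2\le-\tfrac\tau2\|\rho\|^2,$$
which bounds the first term.

Let $\lambda$ solve (2) for $v$ and $q$. Since $v=\ell(\lambda)+\rho$,
$$\dot\lambda=\vec H(\lambda)+\sum\rho_i\vec\ell_i(\lambda).$$
The curves $\lambda(t)$ and $e^{(t-1)\vec H}q$ agree at $t=1$ and stay in a compact set independent of $v$. By Gronwall's inequality their distance is at most $C\|\rho\|$. Thus $\|D^*q-N_q\|\le C\|\rho\|$, which bounds the second term. ∎

The next lemma is a Bernstein-type inequality for analytic families. Such inequalities, and their proof through the ideal of Taylor coefficients, are known; see [FY]. A related estimate is used in sub-Riemannian geometry in [BaR].

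**Lemma 5.** *Let $Z$ be an analytic manifold, $F:Z\times\mathbb R\to\mathbb R$ an analytic function, and $K\subset Z$ compact. For any nondegenerate compact intervals $I,I'$ there is $C$ such that*
$$\|F(\mu,\cdot)\|_{L^2(I)}\le C\|F(\mu,\cdot)\|_{L^2(I')}\qquad\text{for all }\mu\in K .$$

*Proof.* Fix $(\mu_0,t_0)$, translate so that $t_0=0$, and expand $F=\sum_jc_j(\mu)t^j$. The ring of analytic germs at $(\mu_0,0)$ is local and Noetherian. So the ideal $\mathcal I$ generated by all the $c_j$ is generated by $c_0,\dots,c_N$ for some $N$.

Write $F=\sum_{j\le N}c_jt^j+t^{N+1}S$. Then $S\in\mathcal I+(t^k)$ for every $k$, so $S\in\mathcal I$ by Krull's intersection theorem. Therefore
$$F(\mu,t)=\sum_{j\le N}c_j(\mu)\varphi_j(\mu,t),\qquad\varphi_j=t^j+t^{N+1}S_j(\mu,t),$$
with all functions analytic near $W\times[-r,r]$, for some $r>0$ and some compact neighbourhood $W$ of $\mu_0$.

For each $\mu\in W$, the functions $\varphi_j(\mu,\cdot)$ have independent $N$-jets at $0$. By analyticity they are independent on every nondegenerate interval $I\subset[-r,r]$. By compactness of $W$, the norm $\|F(\mu,\cdot)\|_{L^2(I)}$ is then comparable to $|(c_0(\mu),\dots,c_N(\mu))|$, with constants depending on $I$ but not on $\mu\in W$.

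This proves the inequality for $\mu$ near $\mu_0$ and intervals near $t_0$. A finite chain of overlapping intervals gives it for the given $I,I'$ and $\mu$ near $\mu_0$. A finite cover of $K$ finishes the proof. ∎

**Proposition 6.** *Let the structure be analytic and let $f$ be Lipschitz near $y$. Fix $a\in(0,1)$, $R>0$ and a compact set $K'\subset T^*M$. There are $c>0$ and a neighbourhood $U$ of $y$ such that*
$$\operatorname{exc}(v)\ge c\|v-N_p\|^2$$
*whenever $p\in K'$, $\|v\|\le R$, $E(v)\in U$, and $v=N_p$ on $[a,1]$.*

*Proof.* Take $U$, $K$ and $q$ from Lemma 4. Apply Lemma 5 to the components of $N_q(t)-N_p(t)$, with parameter $(q,p)\in K\times K'$. Since $N_p=v$ on $[a,1]$,
$$\|N_q-N_p\|\le C\|N_q-N_p\|_{L^2(a,1)}\le C\|N_q-v\|.$$
Hence $\|v-N_p\|^2\le(1+C)^2\|v-N_q\|^2\le C'\operatorname{exc}(v)$. ∎

## 4. Proof of Theorem 1

Let $u$ be the minimizing control of $\gamma$, and put $z=\gamma(a)$. Suppose, for a contradiction, that $f$ is Lipschitz near $z$ and that $\kappa(z)\le0$ in some chart.

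The plan is to approximate $\gamma$ by minimizers ending at points where $|df|$ is almost maximal. We then blow up at the scale $\delta^2$, where $\delta$ measures how close these minimizers are to being abnormal.

**Step 1. Reduction to a unique minimizer.** Choose $a<b<b'<1$ so close to $a$ that $f$ is Lipschitz near $\gamma(b)$ and $\gamma(b')$.

Let $v$ be any minimizing control on $[0,b]$ from $x$ to $\gamma(b)$, and extend it by $u$ on $[b,b']$. Both $v$ and $u|_{[0,b']}$ are minimizers to $\gamma(b')$. By Lemma 4 they are normal, hence analytic in time. They agree on $[b,b']$, so they coincide.

Restrict $\gamma$ to $[0,b]$, rescale time, and rename $a/b$ as $a$. We may thus assume that $u$ is the unique minimizer to $y=\gamma(1)$ and that $f$ is Lipschitz near $y$. The control $u$ is still abnormal, and $z=\gamma(a)$ with $0<a<1$.

**Step 2. Approximating minimizers.** Work in a chart around $y$, and let
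$$\Lambda=\lim_{r\downarrow0}\operatorname{Lip}\big(f;B(y,r)\big),$$
where $B(y,r)$ is the Euclidean ball. By Rademacher's theorem there are differentiability points $y_k\to y$ with
$$p_k:=df(y_k)\to p,\qquad|p|=\Lambda .$$
By (3), the minimizer to $y_k$ is $u_k=N_{p_k}=dE(u_k)^*p_k$. Its limit $N_p$ is a minimizer to $y$, so $u_k\to u$.

Let $\mathcal H_a\subset\mathcal H$ consist of the controls vanishing on $[a,1]$. Put
$$D_k=dE(u_k)|_{\mathcal H_a},\qquad\delta_k=\min_{|\xi|=1}\|D_k^*\xi\|,$$
and let the unit covector $\xi_k$ attain the minimum. Since $u$ is abnormal, $\delta_k\to0$. Passing to a subsequence, $\xi_k\to\xi$ with $|\xi|=1$.

Below, $k$ is large and all constants are independent of $k$.

**Step 3. The cost with the final arc frozen.** For $\eta$ near $y$ define
$$g_k(\eta)=\min\{J(v):E(v)=\eta,\ v=u_k\text{ on }[a,1]\}.$$
Then $g_k\ge f$ and $g_k(y_k)=f(y_k)$. Let $Q_k$ be the flow of $\sum_i(u_k)_i(t)X_i$ from time $1$ back to time $a$. We have
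$$g_k(\eta)=\frac1a f(Q_k\eta)+\frac12\int_a^1|u_k|^2dt .$$
The diffeomorphisms $Q_k$ converge in $C^2$ near $y$, and $Q_ky\to z$. So the $g_k$ are uniformly Lipschitz on a fixed ball around $y$.

Moreover $Q_k(\eta\pm h)=Q_k\eta\pm dQ_k(\eta)h+O(|h|^2)$. Since $f$ is Lipschitz near $z$ and $\kappa(z)\le0$, it follows that
$$\limsup_{k\to\infty}\frac{g_k(\eta_k+h_k)+g_k(\eta_k-h_k)-2g_k(\eta_k)}{|h_k|}\le0\quad\text{whenever }\eta_k\to y,\ 0\ne h_k\to0.\tag{5}$$

**Step 4. A lower bound.** Let $|h|$ be small, let $v$ realize $g_k(y_k+h)$, and put $w=v-u_k\in\mathcal H_a$. The norm of $v$ is uniformly bounded, so Proposition 6 gives
$$g_k(y_k+h)-f(y_k+h)=\operatorname{exc}(v)\ge c\|w\|^2 .$$
The left side is $O(|h|)$, so $\|w\|$ is small. Taylor's formula gives $h=D_kw+O(\|w\|^2)$, and therefore
$$|\xi_k\cdot h|\le\delta_k\|w\|+C\|w\|^2\le\delta_k^2+(C+1)\|w\|^2 .$$
Hence there are $c_1,r_1>0$ such that
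$$g_k(y_k+h)\ge f(y_k+h)+c_1\big(|\xi_k\cdot h|-\delta_k^2\big)\qquad(|h|\le r_1).\tag{6}$$

Suppose that $\delta_k=0$ for infinitely many $k$. Since $f$ is differentiable at $y_k$, we can choose $0<t_k<1/k$ with
$$f(y_k+t_k\xi_k)+f(y_k-t_k\xi_k)-2f(y_k)\ge-c_1t_k .$$
For those $k$, by (6), the same second difference of $g_k$ is at least $c_1t_k$. This contradicts (5). So we may assume that $\delta_k>0$ for all $k$.

**Step 5. An upper bound.** By the definition of $\delta_k$, for each $h$ there is $w\in\mathcal H_a$ with $D_kw=h$ and $\|w\|\le|h|/\delta_k$. If $|h|/\delta_k$ is small, then
$$E(u_k+w)=y_k+h+O(\|w\|^2),\qquad J(u_k+w)=f(y_k)+p_k\cdot h+\tfrac12\|w\|^2 .$$
The second identity uses $u_k=dE(u_k)^*p_k$. Now $g_k(E(u_k+w))\le J(u_k+w)$, and the $g_k$ are uniformly Lipschitz. So for some $r_2>0$,
$$g_k(y_k+h)\le f(y_k)+p_k\cdot h+C\frac{|h|^2}{\delta_k^2}\qquad(|h|\le r_2\delta_k).\tag{7}$$

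**Step 6. Blow-up.** The functions
$$G_k(h)=\frac{g_k(y_k+\delta_k^2h)-f(y_k)}{\delta_k^2}$$
vanish at $0$ and are uniformly Lipschitz on balls exhausting $\mathbb R^n$. A subsequence converges locally uniformly to a continuous function $G$. By (5), $G$ is midpoint concave, hence concave.

By (7), $G(h)\le p\cdot h+C|h|^2$. Concavity and $G(0)=0$ give $G(h)\le G(th)/t$ for $0<t<1$. Letting $t\to0$ yields
$$G(h)\le p\cdot h .$$
On the other hand, (6) and the definition of $\Lambda$ give
$$G(h)\ge-\Lambda|h|+c_1\big(|\xi\cdot h|-1\big).$$
Combine these two inequalities, replace $h$ by $Th$, divide by $T$, and let $T\to\infty$. We obtain
$$c_1|\xi\cdot h|-p\cdot h\le\Lambda|h|\qquad\text{for all }h\in\mathbb R^n .$$
Thus $|p+c_1\xi|\le\Lambda$ and $|p-c_1\xi|\le\Lambda$. This is impossible, because
$$|p+c_1\xi|^2+|p-c_1\xi|^2=2\Lambda^2+2c_1^2 .\qquad∎$$

## 5. Proof of Theorem 2

**1 ⇒ 2.** This is the result of [CR, FR], valid for smooth structures; we recall the argument. By the compactness in (F1), the differentials $dE(v)$ are uniformly surjective as $v$ ranges over the minimizers to points $z$ near $y$. The implicit function theorem then gives covectors $q_z$ such that $f(z+h)\le f(z)+q_z\cdot h+C|h|^2$ for $|h|\le r$, with $C$ and $r$ independent of $z$. Add the inequalities for $h$ and $-h$.

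**2 ⇒ 3 ⇒ 4.** A continuous semiconcave function is semiconcave with a linear modulus. Semiconcavity with any modulus implies local Lipschitz continuity. See [CS, Proposition 1.1.3 and Theorem 2.1.7]. Taking $\theta=\frac12$ in the definition gives $\kappa\le0$.

**4 ⇒ 1.** If an abnormal minimizer ended at $y$, then Theorem 1 with $a$ close to $1$ would contradict 4.

**The $C^1$ statement.** Let $f$ be $C^1$ on an open set $U\ni y$. Condition 4 holds at every point of $U$, so $U\cap\operatorname{Abn}(x)=\emptyset$. By (3),
$$\Psi(z)=e^{-\vec H}(df(z))$$
is the initial covector of the minimizer to $z\in U$. The map $\Psi:U\to T^*_xM$ is continuous and $\exp_x\circ\Psi=\mathrm{id}$. By invariance of domain, $\Psi(U)$ is open.

Put $\lambda=\Psi(y)$. Then $T\lambda\in\Psi(U)$ for some $T>1$, so $t\mapsto\exp_x(t\lambda)$ is a non-abnormal minimizer on $[0,T]$. It has no abnormal subarc. Indeed, along any solution of the differential equation in (2) over this curve, $\ell$ is analytic in time, so it vanishes identically if it vanishes on an interval.

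By (F3), $\lambda$ is a regular point of $\exp_x$. Hence $\Psi$ is the analytic local inverse of $\exp_x$, and $f=H\circ\Psi$ is analytic near $y$. ∎

## 6. Smooth structures

### Proof of Theorem 3(a)

One direction is the implication 1 ⇒ 2 above. For the other, suppose that $f$ is locally semiconcave off $x$, and that $\gamma$ is a nonconstant abnormal minimizer from $x$, parametrized by arclength.

By Lemma 4, $\gamma$ has a normal lift $\lambda(t)$. It also has an abnormal lift $\xi(t)$. Both $\lambda\pm\xi$ are trajectories of $\vec H$ on the level $2H=1$.

The method of characteristics gives smooth functions $\phi_\pm$ near $x$ with $2H(d\phi_\pm)=1$ and, for small $t$,
$$\phi_\pm(\gamma(t))=t,\qquad d\phi_\pm(\gamma(t))=\lambda(t)\pm\xi(t).$$
To construct them, prescribe the value $0$ on a hypersurface through $x$ tangent to $\ker(\lambda(0)\pm\xi(0))$. It is noncharacteristic because $\langle\lambda\pm\xi,\dot\gamma\rangle=1$.

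The horizontal gradients of $\phi_\pm$ have unit length, so $\phi_\pm\le d(x,\cdot)$ near $x$. Fix a small $t>0$. The covectors $\lambda(t)$ and $\xi(t)$ are independent, so there is a vector $v$ with $\langle\lambda(t),v\rangle=0$ and $\langle\xi(t),v\rangle=1$. Then
$$d(x,\gamma(t)+\beta v)\ge\max_\pm\phi_\pm(\gamma(t)+\beta v)\ge t+|\beta|-C\beta^2 .$$
This contradicts semiconcavity near $\gamma(t)$. ∎

### Proof of Theorem 3(b)

We make two further minimizers merge with an abnormal one before its endpoint. This uses the branching of normal geodesics in smooth structures, discovered by Mietton and Rizzi [MR]. All gradients below are horizontal gradients.

**Step 1. A model on $\mathbb R^4$.** Choose a smooth function $\beta$ with $\beta=0$ on $[0,\infty)$ and $0<\beta<1$ on $(-\infty,0)$. Put
$$\theta(s,r)=r^2e^s+\beta(s),\qquad X_1=\partial_s+\cos\theta\,\partial_{z_1},\qquad X_2=\partial_r+\sin\theta\,\partial_{z_2}.$$
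Then
$$[X_1,X_2]=\theta_r\sin\theta\,\partial_{z_1}+\theta_s\cos\theta\,\partial_{z_2}.$$
For fixed $s$, the two coefficients are analytic in $r$ and not identically zero. One is odd and the other is even, so their Taylor series in $r$ are independent at every point. Thus $X_1$, $X_2$ and the fields $\operatorname{ad}_{X_2}^kX_1$ span the tangent space everywhere.

So the structure is bracket generating, and it is complete because the coefficients are bounded. Also, no nontrivial integral arc of $X_2$ is abnormal, since an abnormal lift would annihilate all the fields just listed.

Consider the integral curve of $X_1$
$$\gamma(t)=\Big(t,\,0,\,\int_0^t\cos\beta,\,0\Big),\qquad-4\le t\le1,$$
and set $x=\gamma(-4)$ and $y=\gamma(1)=(1,0,1,0)$. The function $\chi=z_1-\int_0^s\cos\beta$ vanishes on $\gamma$ and satisfies
$$X_1\chi=\cos\theta-\cos\beta=O(r^2),\qquad X_2\chi=0 .$$
Hence $\chi\circ E$ vanishes to second order at the control of $\gamma$. Since $d\chi\neq0$, the curve $\gamma$ is abnormal.

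The functions $\phi_\pm=z_1\mp z_2$ have unit gradients $\cos\theta\,X_1\mp\sin\theta\,X_2$. Let $\sigma_\pm:[-\varepsilon,1]\to\mathbb R^4$ be their gradient lines with $\sigma_\pm(0)=0$, where $\varepsilon\in(0,1)$ is small. Then $\phi_\pm(\sigma_\pm(t))=t$, and $\sigma_\pm=\gamma$ on $[0,1]$. For $t<0$ we have $0<\theta<\pi/2$ and $\pm r>0$ at $\sigma_\pm(t)$.

**Step 2. Joining $\sigma_\pm$ to $x$.** Choose a smooth embedded regular arc $c_+$ in the $(s,r)$-plane, from $(-4,0)$ to $(0,0)$, such that:

- it lies in $\{r>0\}$ except for its endpoints;
- it begins with the segment $\{-4\}\times[0,2]$;
- it meets the strip $-3\le s\le-2$ exactly in $[-3,-2]\times\{3\}$;
- it ends with the projection of $\sigma_+|_{[-\varepsilon,0]}$.

Let $c_-$ be its reflection in the $s$-axis. Put
$$M=\big(\mathbb R^2\setminus([-3,-2]\times\{-1,1\})\big)\times\mathbb R^2 .$$
Take $\nu\in C_c^\infty((-3,-2))$ with $\int\nu=1$. On $\{\pm r>1\}$, replace $X_1$ by $X_1+\nu(s)V_\pm$, where $V_\pm$ are constant combinations of $\partial_{z_1},\partial_{z_2}$. The new field is smooth on $M$, and its brackets with $X_2$ are unchanged.

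This modification translates the endpoint of the horizontal lift of $c_\pm$ by $V_\pm$. Choose $V_\pm$ so that the lift $\Sigma_\pm$ starting at $x$ ends at the origin. It then ends with the arc $\sigma_\pm|_{[-\varepsilon,0]}$.

Let $\Delta=\operatorname{span}(X_1,X_2)$, let $g_0$ be the metric making this frame orthonormal, and let $d_0$ be the resulting (incomplete) distance on $M$. Put
$$D=d_0(x,\cdot)-4,\qquad\Gamma=\gamma([-4,1])\cup\Sigma_+\cup\Sigma_- .$$
The $g_0$-length of a horizontal curve is the Euclidean length of its planar projection. Hence $D\ge s$ and $D(\gamma(t))=t$.

**Step 3. Comparing $D$, $\phi_+$ and $\phi_-$.** We claim that
$$\min(D,\phi_+,\phi_-)=\begin{cases}D&\text{near }\gamma(-1),\\ \phi_\pm&\text{near }q'_\pm:=\sigma_\pm(-\varepsilon/2),\\ z_1-|z_2|&\text{near }y.\end{cases}\tag{8}$$

At $\gamma(-1)$ we have $\phi_\pm=-\int_{-1}^0\cos\beta>-1=D$. This proves the first case.

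Along $\sigma_\pm$, for $t<0$, the derivatives of $s$ and $\phi_\mp$ are $\cos\theta<1$ and $\cos2\theta<1$. Both functions vanish at $t=0$, so both exceed $t=\phi_\pm$ for $t<0$. Since $D\ge s$, this proves the second case.

For the third, consider the region $|r|<\frac12$, $s<2$. There $\beta\le\theta<\pi$, so $s+\chi$ has gradient of length $|1+\cos\theta-\cos\beta|\le1$. Almost minimizing curves from $x$ to points near $y$ have length close to $5$, so they stay in this region. Therefore, near $y$,
$$D\ge s+\chi=z_1\ge z_1-|z_2|=\min(\phi_+,\phi_-).$$
This proves (8).

**Step 4. Changing the metric along $\Sigma_\pm$.** Let $q_\pm\in\Sigma_\pm$ be the point over $(-4,\pm\frac12)$. The arc of $\Sigma_\pm$ from $x$ to $q_\pm$ projects to a straight segment. It is therefore the unique minimizer to $q_\pm$, and it remains minimizing slightly beyond $q_\pm$. By Step 1 it has no abnormal subarc.

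On the unit ball around $x$, the function $d_0(x,\cdot)$ agrees with the distance from $x$ in the complete model of Step 1. By (F3), $D$ is smooth near $q_\pm$. Its gradient there has unit length and is tangent to $\Sigma_\pm$.

Let $A_\pm\subset\Sigma_\pm$ be the arc from $q_\pm$ to $q'_\pm$. We have
$$D(q_\pm)=-\tfrac72<-\tfrac\varepsilon2=\phi_\pm(q'_\pm).$$
So there is a smooth function $\psi_\pm$ near $A_\pm$ which has positive derivative along $A_\pm$, equals $D$ near $q_\pm$, and equals $\phi_\pm$ near $q'_\pm$.

By a partition of unity, choose a horizontal field $Z_\pm$ near $A_\pm$ which is tangent to $A_\pm$, satisfies $Z_\pm\psi_\pm=1$, and equals the $g_0$-gradient of $\psi_\pm$ near both endpoints. Define a metric on $\Delta$ near $A_\pm$ by keeping $g_0$ on the line $\Delta\cap\ker d\psi_\pm$ and declaring $Z_\pm$ to be a unit vector orthogonal to that line. In this metric $\psi_\pm$ has unit gradient $Z_\pm$.

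The new metric equals $g_0$ near the endpoints of $A_\pm$. A cutoff therefore gives a smooth metric $g_1$ on $\Delta$ which equals the new metric near $A_\pm$, and equals $g_0$ near the closure of $\Gamma\setminus(A_+\cup A_-)$.

**Step 5. The final metric and the lower bound.** Define $\Phi$ on a neighbourhood of $\Gamma$ as follows:

- $\Phi=D$ near $\gamma([-4,-1])$ and near the two arcs from $x$ to $q_\pm$;
- $\Phi=\psi_\pm$ near $A_\pm$;
- $\Phi=\min(D,\phi_+,\phi_-)$ near $\gamma([-1,1])\cup\sigma_+([-\varepsilon/2,0])\cup\sigma_-([-\varepsilon/2,0])$.

These compact pieces of $\Gamma$ meet only at $q_\pm$, $q'_\pm$ and $\gamma(-1)$. Near those points the definitions agree, by Step 4 and (8). So $\Phi$ is well defined on a small neighbourhood $\mathcal N$ of $\Gamma$. After shrinking $\mathcal N$, it is $1$-Lipschitz with respect to $g_1$-arclength along horizontal curves in $\mathcal N$.

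Take $\alpha\in C_c^\infty(\mathcal N)$ equal to $1$ on an open set $\mathcal N'\supset\Gamma$. For some $L\ge1$, the function $\alpha\Phi$ is $L$-Lipschitz with respect to $g_1$-arclength along all horizontal curves in $M$.

Choose a smooth function $\varrho\ge1$ with $\varrho=1$ near $\Gamma$ and $\varrho\ge L$ outside $\mathcal N'$. Take it so large outside a compact set that $g=\varrho^2g_1$ dominates there the restriction to $\Delta$ of a complete Riemannian metric on $M$. The distance $d$ of $(\Delta,g)$ is then complete, and $\alpha\Phi$ is $1$-Lipschitz for $d$.

Since $\Phi(x)=-4$, (8) gives
$$d(x,\cdot)\ge4+z_1-|z_2|\quad\text{near }y.\tag{9}$$
In particular $d(x,y)\ge5$. Near $\gamma$ the structure is that of Step 1, so $\gamma$ has length $5$ and is abnormal. Thus $y\in\operatorname{Abn}(x)$.

**Step 6. The upper bound.** Fix a sign. The functions $\psi_\pm$ and $\phi_\pm$ glue to a smooth function with unit $g$-gradient near $A_\pm\cup\sigma_\pm([-\varepsilon/2,1])$. This arc is a gradient line of length $9/2$ from $q_\pm$ to $y$.

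Start at a point $\eta$ near $y$ and follow the gradient flow backwards for time $9/2$. We reach a point $\eta'$ near $q_\pm$ with $D(\eta')=\phi_\pm(\eta)-\frac92$.

By compactness of minimizers and uniqueness at $q_\pm$, a $g_0$-minimizer from $x$ to $\eta'$ is uniformly close to the arc from $x$ to $q_\pm$. It therefore lies in the region where $g=g_0$. Hence
$$d(x,\eta)\le\big(D(\eta')+4\big)+\tfrac92=4+\phi_\pm(\eta).$$
Using both signs and (9), we get $d(x,\cdot)=4+z_1-|z_2|$ near $y$. So $f$ is the minimum of two smooth functions near $y$, and is semiconcave there. ∎
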